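# Ultraflat unimodular polynomials with error $n^{1/6+\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$ there is a polynomial with $n$ coefficients of modulus one whose modulus on the unit circle is $\sqrt n+O_\varepsilon(n^{1/6+\varepsilon})$. The previous exponent, due to Bombieri and Bourgain, was $7/18$. This lowers the exponent in Littlewood's $L^4$ problem from $3/2$ to $4/3$, answers a question of Schmidt, and proves a conjecture of Mercer. We also construct unimodular sequences whose nontrivial aperiodic autocorrelations are all $O_\varepsilon(n^{1/4+\varepsilon})$.

## 1. Introduction

Let $\mathcal U_n$ be the set of polynomials $P(z)=\sum_{k=0}^{n-1}a_kz^k$ with all $|a_k|=1$. Norms of polynomials are taken on the unit circle with normalized measure, so $\|P\|_2=\sqrt n$. Write $\|P\|_0$ for the Mahler measure. The aperiodic autocorrelations are $C_u(a)=\sum_k a_{k+u}\overline{a_k}$, and
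$$\|P\|_4^4-n^2=2\sum_{u\ge1}|C_u(a)|^2 .$$

### Previous results

To my knowledge, the best known bounds are as follows.

* **Uniform flatness.** Disproving a conjecture of Erdős, Kahane [Ka] found $P\in\mathcal U_n$ with $|P|=\sqrt n+O(n^{1/2-1/17}\sqrt{\log n})$ on the circle. Bombieri and Bourgain [BB] reduced the error to $O(n^{7/18+\varepsilon})$. See [E] for the history. A recent preprint [O] announces error $o(\sqrt n)$ with coefficients $\pm1$.
* **The $L^4$ norm.** Littlewood [L] asked how slowly $\|P\|_4^4-n^2$ can grow. Schmidt [S1] proved that Frank sequences give $(4/\pi^2+o(1))n^{3/2}$, and asked whether any family does better. Mercer [M] conjectured that $o(n^{3/2})$ is attainable for all lengths, with roots of unity as coefficients.
* **Small norms.** Newman [N] obtained $\|P\|_1\ge\sqrt n-O(1)$. Beller and Newman [BN] obtained $\|P\|_0\ge\sqrt n-O(\log n)$.
* **Peak sidelobes.** Turyn proved that Frank sequences have $\max_{u\ge1}|C_u|\sim\sqrt n/\pi$; see [S2, §4.2].

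### New results

**Theorem 1.** For every $\varepsilon>0$ and every $n\ge1$ there is $P\in\mathcal U_n$ with
$$\max_{|z|=1}\big||P(z)|-\sqrt n\big|\ll_\varepsilon n^{1/6+\varepsilon}.$$

**Corollary 2.** For every $\varepsilon>0$ and every $n\ge1$ there is $P\in\mathcal U_n$ with
$$\|P\|_4^4-n^2\ll_\varepsilon n^{4/3+\varepsilon},\qquad \|P\|_1\ge\|P\|_0\ge\sqrt n-O_\varepsilon(n^{-1/6+\varepsilon}).$$

**Theorem 3.** For every $\varepsilon>0$ and every $n\ge2$ there are unimodular $a_0,\dots,a_{n-1}$ with
$$\max_{u\ge1}|C_u(a)|\ll_\varepsilon n^{1/4+\varepsilon}.$$

Rounding the coefficients to the nearest $n$th roots of unity changes $P$ and each $C_u$ by $O(1)$. So all three results hold with such coefficients. In particular, Schmidt's question has a positive answer and Mercer's conjecture is true. The constructions are probabilistic, and I do not claim that the exponents are optimal.

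### Method

The starting idea comes from McKee, Sun and Ye [MSY]. They bring the phase to quadratic form, carry stationary phase to high order, and keep the boundary terms explicit, so that the terms from adjacent pieces cancel.

For the Gauss coefficients $e^{\pi ik^2/n}$, the stationary point contributes exactly $\sqrt n$ in modulus, and the whole error comes from the endpoints. We use the full stationary phase expansion in its summed form, an operator $U$. Each endpoint is replaced by a random boundary layer (§3), whose contribution is kept exactly and estimated in §4. After joining the two ends on the circle (§5), we cancel the effect of this contribution on $|P|$ by a telescoping series of phase corrections (§6).

Smoothed Gauss coefficients and Poisson summation are used in [BB], following Littlewood and Kahane. Reducing endpoint ripples by phase corrections is an old idea in radar [CP]. The Möbius substitution in §3 is the basic step of Schur's algorithm. The random rounding in §7 is Körner's [Kö].

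## 2. Conventions and stationary phase

Write $e(t)=e^{2\pi it}$ and $\hat f(m)=\int f(x)e(-mx)\,dx$. Fix $0<\eta<1/100$, let $n$ be large, and put
$$N=\sqrt n,\qquad W=N^\eta,\qquad L=N^{2/3},\qquad J=\lfloor N^{1/3}W^{-4}\rfloor .$$
Constants $c,C$ and implied constants may depend on $\eta$ and on orders of derivatives or moments. We write $X\lesssim X'$, or $X=\tilde O(X')$, if $|X|\ll W^{C_0}X'$ with an *absolute* exponent $C_0$. Since $\eta$ is arbitrary and $N/L=n^{1/6}$, Theorem 1 requires the error $\tilde O(N/L)$.

A quantity is *negligible* if it is $O_A(N^{-A})$ for every $A$. A function $f$ *lives on* a set if $f(x)\ll_A(N+|x|)^{-A}$ off that set, for every $A$. It has *spectrum in* $\Omega$ if $\hat f$ lives on $\Omega$.

Every Schwartz function below has each seminorm bounded by a power of $N$. If such a function lives on the empty set, interpolation shows that all its seminorms are negligible. We discard such functions.

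We use the standard nonstationary phase estimate, proved by repeated integration by parts (compare [MSY, Theorem 1.1]). Let $b$ be smooth and supported in an interval $I$, with $b^{(k)}\ll\ell^{-k}$ for $k\ge0$. Let $\varphi$ be real, with $|\varphi'|\gg X/\ell$ and $\varphi^{(k)}\ll X\ell^{-k}$ for $k\ge2$ on $I$. Then
$$\int b\,e(\varphi)\ll_A|I|X^{-A}.\tag{1}$$

Let $U^j$ be the Fourier multiplier $e(-jm^2/2)$, and let $U=U^1$. For $j\ne0$,
$$U^jf(x)=\frac{e(-\operatorname{sgn}(j)/8)}{\sqrt{|j|}}\int e\Big(\frac{(x-y)^2}{2j}\Big)f(y)\,dy .\tag{2}$$
We have $\overline{U^jf}=U^{-j}\bar f$, and $U$ commutes with the reflection $f^*(x)=f(N-x)$. For Schwartz $v$, Poisson summation gives
$$\Big|\sum_{k\in\mathbb Z}e\Big(\frac{k^2}{2n}-\frac{k\xi}N\Big)v\Big(\frac kN\Big)\Big|
=N\Big|\sum_{l\in\mathbb Z}e\Big(-lN\xi-\frac{l^2n}2\Big)Uv(\xi+lN)\Big|.\tag{3}$$

A *chirp of rate $\alpha$ and bandwidth $B\ge1$* is a function $e(\alpha x^2/2)A(x)$, where $A$ is Schwartz and $\hat A$ is supported in an interval of length $B$. Rates and bandwidths add under multiplication, and reflection preserves them. By (2), if $f$ is supported in $[-W,W]$ and $j$ is a nonzero integer, then $U^jf$ is a chirp of rate $1/j$ and bandwidth $2W$.

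**Lemma 4.**

(a) Suppose $f$ lives on $I$ and has spectrum in $\Omega$, where $I,\Omega\subset[-N^2,N^2]$ are intervals. For $1\le j\le N$, the function $U^jf$ lives on $I+j\Omega+[-jW,jW]$.

(b) If $f$ is a chirp of rate $\alpha$ and bandwidth $B$, and $0<|1+\alpha|\le3$, then
$$\|Uf\|_\infty\ll B|1+\alpha|^{-1}\|f\|_\infty .$$

*Proof.* (a) Take a smooth cutoff $\beta$ equal to $1$ on $\Omega$ and supported within distance $1$ of it. Up to a negligible function, $U^jf$ is the convolution of $f$ with $\int\beta(m)e(xm-jm^2/2)\,dm$. By (1), this kernel lives within $jW/2$ of $j\Omega$.

(b) Put $D=1+\alpha$, so that $|Uf(\xi)|=|\int A(x)e(Dx^2/2-\xi x)\,dx|$. After shifting $\xi$, we may assume $\hat A$ is supported in $[-B,B]$. Then $A=A*k_B$, where $k_B(t)=Bk(Bt)$ and $k$ is a fixed Schwartz function. Hence
$$|Uf(\xi)|\le\|A\|_\infty\int\Big|\int k_B(t)\,e\big(Dt^2/2+(Dx-\xi)t\big)\,dt\Big|\,dx .$$
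The inner integral is $\ll(1+|Dx-\xi|/B)^{-2}$. ∎

## 3. The boundary layer

### A smooth step

Put $\tau=W-i/2$ and
$$\Gamma(x)=\tau^{-1/2}e^{-\pi(x-W/2)^2/\tau},\qquad \chi(x)=\int_{-\infty}^x\Gamma,\qquad \chi_0=\chi+\chi^*-1 .$$
Then $\int\Gamma=1$. The function $\chi$ is negligible for $x\le1$, and $1-\chi$ is negligible for $x\ge W-3$.

The Schwartz function $\chi_0$ is the indicator of $[W/2,N-W/2]$ convolved with a centred Gaussian. It lives on $[1,N-1]$ and has spectrum in $[-\frac12,\frac12]$. Since $U$ replaces $\tau$ by $\tau+i=\bar\tau$,
$$U\chi_0=\overline{\chi_0}.\tag{4}$$

For $|x-W/2|\le W^{2/3}$ we have $\arg\Gamma=o(1)$ and $\Gamma^{(k)}\ll|\Gamma|$. For $|x-W/2|\ge W^{2/3}-1$, the function $\Gamma$ and its derivatives are negligible and decay rapidly. So, up to negligible errors, both $\chi$ and $1-\chi$ lie in the sector $|\arg z|\le\pi/4$. That is, $\chi$ lies in the square with diagonal $[0,1]$, where $|1-z|\ll1-|z|$.

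Also, up to negligible errors,
$$|\Gamma(x)|\ll\operatorname{Re}\int_x^{x+1}\Gamma\le|1-\chi(x)|.$$
Therefore $\omega=(1-1/L)\chi$ and $\delta=1-|\omega|^2$ satisfy, on all of $\mathbb R$,
$$1/L\le\delta\le1,\qquad |1-\omega|\ll\delta,\qquad \omega^{(k)},\ \delta^{(k)}\ll\delta\quad(k\ge1).\tag{5}$$

### A random unimodular function with mean close to $\omega$

Fix a smooth nondecreasing $\sigma$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Fix a smooth $\kappa\ge0$ supported in $[-1,1]$ with $\sum_{s\in\mathbb Z}\kappa(t-s)=1$. Thus $\kappa(0)=\int\kappa=1$.

Let $u_2,u_3,\dots$ be independent random variables with a fixed smooth density supported in $[-1,1]$. Define
$$\lambda=L\delta,\qquad \Lambda(x)=\int_x^W\lambda,\qquad \Psi(t)=W^2t+W\sum_{s\ge2}u_s\kappa(t-s),$$
$$\psi=-\Psi\circ\Lambda,\qquad \zeta=e(\psi),\qquad V=\frac{\omega+\zeta}{1+\bar\omega\zeta}.$$
Then $1\le\lambda\le L$, $\psi'\asymp W^2\lambda$, and $\psi^{(k)}\ll W^2\lambda^k$ for $k\ge1$. Moreover $|V|=1$, and
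$$V-\omega=\frac{\delta\zeta}{1+\bar\omega\zeta}=\delta\sum_{h\ge1}(-\bar\omega)^{h-1}e(h\psi).\tag{6}$$

For integers $3\le s\le\Lambda(0)+1$, define the *cell* $I_s=\Lambda^{-1}[s-1,s+1]\subset[-1,W]$, and put $\lambda_s=\lambda(\Lambda^{-1}(s))$. The cells are deterministic and have bounded overlap. By (5), $\lambda\asymp\lambda_s$ on $I_s$, and so $|I_s|\asymp1/\lambda_s$. In particular, $O(WM)$ cells have $\lambda_s\le M$. Put
$$\nu_s=\sigma(Lx)\,\kappa(\Lambda-s)(V-\omega),\qquad \nu=\sum_s\nu_s,$$
$$\nu^\flat=\Big(\sigma(4W^2\Lambda)-\sum_{s=3}^\infty\kappa(\Lambda-s)\Big)(V-\omega),$$
$$Y=\chi+\nu+\nu^\flat=\chi+\sigma(Lx)\,\sigma(4W^2\Lambda)(V-\omega).$$
The function $\nu_s$ depends only on $u_{s-1},u_s,u_{s+1}$. The function $\nu^\flat$ is supported where $0\le\Lambda\le3$, and there $\lambda\asymp1$.

The function $Y$ is bounded and equals $\chi$ outside $[0,W]$. Furthermore,
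$$|Y|=1+O(1/L)\ \text{ on }[1/L,\infty),\qquad Y=\sigma(Lx)e(\psi)+\text{negligible}\ \text{ on }[-1,1].\tag{7}$$
Indeed, $Y=V+\chi/L$ where both cutoffs equal $1$. Where $0\le4W^2\Lambda\le1$, we have $\operatorname{Re}\zeta\ge0$ and $\delta\ll1/L$, so $V-\omega\ll1/L$. On $[-1,1]$, $\omega$ is negligible.

**Lemma 5.**

(a) $\|\nu_s\|_1\lesssim1/L$ and $\|\nu^\flat\|_1\lesssim1/L$. Also $\|\mathbb E\nu_s\|_\infty$ is negligible.

(b) Let $q$ be a real polynomial of degree at most $2$ with $W+|q'|\asymp m$ on $[-W,W]$. Then $\int\nu_se(q)$ is negligible unless $W^2\lambda_s\ll m\ll W^3L$.

(c) $\nu$ has spectrum in $[cW^2,CW^3L]$, and $\nu^\flat$ has spectrum in $[-W^3,CW^3L]$.

Apart from the statement about the mean, these hold for every outcome of the $u_s$.

*Proof.* (a) We have $|1+\bar\omega\zeta|\ge\delta/2$, so (5) gives $|1+\bar\omega\zeta|\gg L^{-1}+|1+\zeta|$. Substituting $t=\Lambda(x)$ and using $\Psi'\asymp W^2$,
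$$\|\nu_s\|_1\ll\frac1L\int_{s-1}^{s+1}\frac{dt}{L^{-1}+|1+e(\Psi(t))|}\ll\frac{\log L}L .$$
The same argument applies to $\nu^\flat$.

On $I_s$ we have $t\ge2$, so $\kappa(t-s')\ge1/2$ for some $s'\ge2$. Averaging over $u_{s'}$ gives $\mathbb E\zeta^h\ll_A(hW)^{-A}$. Now use (6).

(b) Expand $\nu_s$ by (6). By (5), the amplitude of $e(h\psi)$ has $k$th derivative $\ll\lambda_s^ke^{-ch\lambda_s/L}$. Here we use that $\lambda\asymp L$ where $\sigma(Lx)$ is not constant. So the terms with $h>WL/\lambda_s$ have negligible sum.

For the other terms, $h\psi'\asymp hW^2\lambda_s$ lies in $[cW^2\lambda_s,CW^3L]$. If $m$ is outside the stated range, then $|h\psi'+q'|\gg hW^2\lambda_s+m$. Also $q''\ll m$. Apply (1) with $\ell=1/\lambda_s$ and $X=hW^2+m/\lambda_s$.

(c) Use the same argument with linear $q$, noting that $\psi'>0$. For $\nu^\flat$ take $\ell=W^{-2}$. Outside the stated frequency interval we then have $X\gg W$. ∎

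## 4. The boundary contributions

For $1\le j\le J$ put
$$f_j=U^j\nu,\qquad f_{-j}=\overline{f_j}=U^{-j}\bar\nu .$$
By Lemmas 4(a) and 5(c),
$$f_j\ \text{ lives on }\ [2W,\,C|j|W^3L]\subset[2W,N/3].\tag{8}$$

**Proposition 6.** Let $c_j=O(1)$, for $1\le|j|\le J$, be deterministic. With probability $1-o(1)$ the following hold:

(i) $|f_j(x)|\lesssim(1+|x|)^{1/2}/(|j|L)$ for all $j$ and $x$;

(ii) $\big\|\sum_jc_jf_j\big\|_\infty\lesssim L^{-1/2}$;

(iii) $\big\|\sum_{(j,j')\ne(-2,-2)}c_jc_{j'}U(f_jf_{j'})\big\|_\infty\lesssim L^{-1}$.

### Tools

**Moments.** For a set $\mathcal A$ of cells, write $\nu_{\mathcal A}=\sum_{s\in\mathcal A}\nu_s$. Let $k(y)$ and $Q(y,y')$ be deterministic and bounded by a power of $N$. Put $k_s=\sup_{I_s}|k|$ and $Q_{ss'}=\sup_{I_s\times I_{s'}}|Q|$. For fixed $p\ge2$, up to negligible terms,
$$\Big\|\int k\,\nu_{\mathcal A}\Big\|_{L^p(\mathbb P)}\lesssim\frac1L\Big(\sum_s k_s^2\Big)^{1/2},\tag{9}$$
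$$\Big\|\iint Q\,\nu_{\mathcal A}(y)\nu_{\mathcal B}(y')\Big\|_{L^p(\mathbb P)}\lesssim\frac1{L^2}\Big[\sum_{|s-s'|\le2}Q_{ss'}+\Big(\sum_{s,s'}Q_{ss'}^2\Big)^{1/2}\Big].\tag{10}$$
Here $s\in\mathcal A$ and $s'\in\mathcal B$, and any factor $\nu$ may be conjugated.

To prove these, first centre each $\nu_s$, which is a negligible change by Lemma 5(a). We use Burkholder's inequality $\|\sum d_i\|_p\ll_p(\sum\|d_i\|_p^2)^{1/2}$ for martingale differences. Within a residue class of $s$ modulo $3$, the $\nu_s$ are independent. This and Lemma 5(a) give (9).

For (10), bound the terms with $|s-s'|\le2$ trivially. Let $d_s$ be the sum of the terms with a given $s$ and with $s'\le s-3$. Within a residue class modulo $3$, the $d_s$ are martingale differences for the filtration generated by $(u_t)_{t\le s+1}$. Conditioning on $\nu_s$ and applying (9) gives $\|d_s\|_p\lesssim L^{-2}(\sum_{s'}Q_{ss'}^2)^{1/2}$. Apply Burkholder's inequality again. The terms with $s\le s'-3$ are symmetric.

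**Sobolev's inequality.** If $|I|\gg1/m$, then
$$\sup_I|k|^2\ll m\int_I\big(|k|^2+m^{-2}|k'|^2\big).\tag{11}$$

**A mean value bound.** Take at most $N$ functions $b_i$ with $b_i^{(k)}\ll W^k$ on $[-2W,2W]$ for $k\ge0$, and real numbers $\theta_i$. Inserting a smooth majorant, expanding the square and using (1) gives
$$\int_{-W}^W\Big|\sum_ib_i(y)e(\theta_iy)\Big|^2dy\lesssim\#\{(i,i'):|\theta_i-\theta_{i'}|\le W^2\}.\tag{12}$$

**A spacing theorem.** We use [RS, Theorem 2] with exponent $-1$. For $\Delta>0$, the number of integer quadruples in $(T/2,T]$ with $|j_1^{-1}+j_2^{-1}-j_3^{-1}-j_4^{-1}|\le\Delta$ satisfies
$$\mathcal N(T,\Delta)\ll_\varepsilon T^\varepsilon(T^2+\Delta T^5).\tag{13}$$

### Proof of Proposition 6

All the functions concerned live on $[-N,N]$ and have derivatives bounded by a fixed power of $N$. It therefore suffices to prove each bound in $L^p(\mathbb P)$ at a fixed point, for every fixed $p$. Markov's inequality with large $p$, and a union bound over a net of $N^{O(1)}$ points, then give the uniform bound at the cost of one factor $W$.

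**(i)** The kernel in (2) has modulus $|j|^{-1/2}$. By Lemma 5(b), only cells with $W^2\lambda_s\ll W+|x/j|$ matter. There are $\lesssim|x/j|$ such cells. Apply (9).

For (ii) and (iii), split the indices $j$ into blocks $T/2<\pm j\le T$, and the cells into classes $M\le\lambda_s<2M$, where $T,M\in\{1,2,4,\dots\}$. There are $O(\log N)$ blocks and classes, so we may treat them separately. Note that $\{-1\}$ and $\{-2\}$ are blocks, and that $T^2\ll L$.

**(ii)** Fix $x$, a block and a class, and put $m=W+|x|/T$. By Lemma 5(b) we may assume $W^2M\ll m\lesssim L$. In particular $m\asymp|x|/T$. Up to a unimodular constant, the kernel is
$$k(y)=\sum_jc_j|j|^{-1/2}e\big((x-y)^2/2j\big).$$
The frequencies $-x/j$ are $\gg m/T$ apart. So (12) gives
$$\int_{-W}^W\big(|k|^2+m^{-2}|k'|^2\big)\lesssim1+T/m .$$
By (11), $\sum_s k_s^2\lesssim m+T\lesssim L$. Apply (9).

**(iii)** Fix the point $\xi$, blocks of sizes $T,T'$, and classes $M,M'$. Put $D=1+1/j+1/j'$. This vanishes only at the excluded pair $(-2,-2)$.

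Evaluating a Gaussian integral shows that our sum has the form in (10), with
$$Q(y,y')=\sum_{j,j'}\frac{c_{jj'}\,e(\varphi)}{|jj'D|^{1/2}},\qquad
\varphi=\frac1{2D}\Big[\frac{(\xi-y)^2}j+\frac{(\xi-y')^2}{j'}+\frac{(y-y')^2}{jj'}\Big],$$
where the $c_{jj'}$ are bounded constants.

In each case below we choose $m,m'$ with $W+|\partial_y\varphi|\asymp m$ and $W+|\partial_{y'}\varphi|\asymp m'$. Lemma 5(b) then lets us assume
$$W^2M\ll m\lesssim L,\qquad W^2M'\ll m'\lesssim L.\tag{14}$$
Define
$$E=\max_{a,b\in\{0,1\}}\ \sup_{|t|\le2W}\int_{-W}^W\big|m^{-a}m'^{-b}(\partial_y^a\partial_{y'}^bQ)(y,y+t)\big|^2dy .$$
Applying (11) in both variables gives $\sum Q_{ss'}^2\lesssim mm'E$.

There are $\lesssim M$ pairs with $|s-s'|\le2$, and their rectangles lie in a strip $|y-y'|\ll1/M$. So the sum of $Q_{ss'}^2$ over these pairs is $\ll mm'E/M$. By Cauchy–Schwarz, the right side of (10) is $\lesssim L^{-2}(mm'E)^{1/2}$. It remains to prove
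$$mm'E\lesssim L^2.\tag{15}$$

*Case A: neither block is $\{-1\}$.* Here $1/6\le D\le3$, and
$$\partial_y\varphi=-\frac{\xi}{jD}+O(W),\qquad \partial_{y'}\varphi=-\frac{\xi}{j'D}+O(W).$$
All second derivatives of $\varphi$ are $O(1)$. Take $m=W+|\xi|/T$ and $m'=W+|\xi|/T'$. By (14), $mT\asymp|\xi|\asymp m'T'$.

Along the line $y'=y+t$, the derivative of $\varphi$ is $\xi(1/D-1)+O(W)$. Apply (12) with the frequencies $\xi(1/D-1)$. It shows that $TT'E$ is $\lesssim$ the number of solutions, within the two blocks, of
$$\Big|\Big(\frac1{j_1}-\frac1{j_2}\Big)+\Big(\frac1{j_1'}-\frac1{j_2'}\Big)\Big|\le\Delta,\qquad \Delta=\frac{9W^2}{|\xi|}.$$
Sort each of the two differences into intervals of length $\Delta$ and apply Cauchy–Schwarz. The number of solutions is then $\ll(\mathcal N(T,\Delta)\,\mathcal N(T',\Delta))^{1/2}$. By (13),
$$\mathcal N(T,\Delta)\lesssim T^2(1+T^2/m)\lesssim T^2L/m,$$
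and likewise for $T'$. Hence $E\lesssim L/\sqrt{mm'}$, and (15) follows from (14).

*Case B: one block is $\{-1\}$.* By symmetry take $j=-1$. Then $|jj'D|=1$ and
$$\varphi=-\tfrac{j'}2(\xi-y)^2+\tfrac12(\xi-y')^2-\tfrac12(y-y')^2 .$$
Since $\partial_{y'}\varphi=y-\xi$, take $m'=W+|\xi|$. By Lemma 5(b) we may assume $|\xi|\gg W^2$. We can then take $m=T'|\xi|$.

Each normalized derivative in $E$ is a sum of $O(1)$ terms, each a bounded function times a sum
$$\sum_{j'}c'_{j'}e(-j'z),\qquad z=(\xi-y)^2/2,$$
with bounded constants $c'_{j'}$. Here $|dz/dy|\asymp|\xi|$, and $z$ ranges over an interval of length $\asymp W|\xi|$. Parseval's identity on unit intervals gives $E\lesssim T'$. Thus $mm'E\lesssim(T'\xi)^2=m^2\lesssim L^2$. ∎

## 5. Joining the two ends

In (3), the two ends of $[0,N]$ meet at $\xi=0$. Their combined contribution there will be the conjugate of
$$Z(y)=\sigma(Ly)e(\psi(y))+\sigma(-Ly)e\big(\psi(-y)+Ny+n/2\big).$$
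This has modulus one except when $|y|<1/L$. The next lemma fills that gap.

**Lemma 7.** There is a smooth $g$ supported in $[-1/L,1/L]$ with $|Z+g|=1$ on $[-1,1]$. Both $\hat g$ and $Ug$ live on $[0,N]$, and
$$|Ug(x)|\lesssim\frac1{L+|x|}+\frac1{L+|N-x|}.\tag{16}$$

*Proof.* Put $K=W^2$, $\ell_0=K/N$, $d(y)=(y^2+\ell_0^2)^{1/2}$, and
$$\mu(y)=\psi'(y)+\kappa(Ly)\frac K{4d(y)}.$$
On $[-1,1]$ we have $\psi'\asymp KL$ and $\psi^{(k)}\ll KL^k$ for $k\ge1$. So for $|y|\le2/L$,
$$\mu\asymp K/d,\qquad \mu\le N/3,\qquad \mu^{(k)}\ll Kd^{-k-1}.$$
Define a real function $\Theta$ on $[-1,1]$ by
$$\Theta'(y)=\sigma(y/\ell_0)\mu(y)+\big(1-\sigma(y/\ell_0)\big)\big(N-\mu(-y)\big)+\vartheta L\kappa(Ly).$$
For $|y|\ge1/L$ this is the derivative of the phase of $Z$. Choose the constant of integration so that $e(\Theta)=Z$ for $y\le-1/L$. Then choose $\vartheta\in[0,1)$ so that the same holds for $y\ge1/L$. Let $g=e(\Theta)-Z$, extended by zero.

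On $|y|\le2/L$ we have $\Theta^{(k)}\ll Kd^{-k}$ for $k\ge2$. In the same range:

* if $y\ge-4\ell_0$, then $\Theta'\asymp K/d$ and $N-\Theta'\asymp N$;
* if $y\le4\ell_0$, then $N-\Theta'\asymp K/d$ and $\Theta'\asymp N$.

Multiply $e(\Theta)$ and the two terms of $Z$ by a smooth cutoff that equals $1$ on $[-1/L,1/L]$ and is supported in $[-2/L,2/L]$. Split the first of these smoothly into a piece on $|y|\le4\ell_0$ and dyadic pieces on either side.

This writes $g$ as a sum of $O(\log N)$ terms $b\,e(\varphi)$. Each has a scale $\ell\ll1/L$ such that $b$ is supported in an interval of length $O(\ell)$, $b^{(k)}\ll\ell^{-k}$, and $\varphi^{(k)}\ll K\ell^{-k}$ for $k\ge2$. One of the positive quantities $\varphi'$ and $N-\varphi'$ is $\asymp K/\ell$, and the other is $\asymp N$.

Such a term contributes $O(\ell)$ to $\hat g(x)$. By (1), with $X\gg K$, its contribution lives on the part of $[0,N]$ where $x\ll K/\ell$, or respectively where $N-x\ll K/\ell$. On that set, $\ell$ is $\lesssim$ the right side of (16).

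Adding $y^2/2$ to $\varphi$ preserves all these estimates. By (2), the same conclusions therefore hold for $Ug$. ∎

## 6. Proof of Theorem 1 and Corollary 2

### Step 1: the telescoping correction

Put $\gamma_0=1$ and $\gamma_j=(-1)^j\max(J-j,0)/(J-1)$ for $j\ge1$. Then $\gamma_1=-1$ and $\gamma_{j-1}-\gamma_{j+1}\ll1/J$. Define
$$H=\sum_{j=1}^J\gamma_j(f_j-f_{-j}),\qquad G=\sum_{j=1}^J(\gamma_{j-1}f_j-\gamma_{j+1}f_{-j}).$$
We have $U\nu=f_1$, $Uf_{-1}=\bar\nu$, and $Uf_j=f_{j+1}$ for $j\ne-1$. Hence
$$U(\nu+H)=\bar\nu+G.\tag{17}$$
The function $H$ is purely imaginary. The function $G$ is nearly so, because
$$\operatorname{Re}G=\operatorname{Re}\sum_{j=1}^J(\gamma_{j-1}-\gamma_{j+1})f_j .$$
Fix an outcome for which Proposition 6 holds for three coefficient sequences: those of $H$, those of $G$, and $J(\gamma_{j-1}-\gamma_{j+1})$. Then
$$\|H\|_\infty,\ \|G\|_\infty\lesssim L^{-1/2},\qquad \|\operatorname{Re}G\|_\infty\lesssim J^{-1}L^{-1/2}\lesssim L^{-1}.$$
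Consequently
$$|1+G|=1+\tilde O(1/L).\tag{18}$$

### Step 2: the amplitude

Define
$$r_0=U^{-1}\bar g,\qquad r_1=U^{-1}\overline{\nu^\flat}-\tfrac12\gamma_2^2f_{-2}^2,\qquad r=r_0+r_1+r_1^* .$$
The term $f_{-2}^2$ is there to remove the pair excluded from Proposition 6(iii).

By Lemmas 4(a) and 5, (8), and Proposition 6(i), the function $r_1$ is $\tilde O(1/L)$ and lives on $[-W^4,CW^3L]$. Also $r_0=\overline{Ug}$. So each $\rho\in\{r_0,r_1,r_1^*\}$ lives on $[-W^4,N+W^4]$ and satisfies
$$|\rho(x)|\lesssim\frac1{L+|x|}+\frac1{L+|N-x|}.\tag{19}$$
Each $\rho$ is also a chirp of rate $-1$ and bandwidth $O(W)$.

Put $\mathbf H=H+H^*$ and
$$v=Y+Y^*-1+\mathbf H+\tfrac12\mathbf H^2-\tfrac18\mathbf H^4+(1+\mathbf H)(r-\bar r).$$
This is a Schwartz function. By (8), all products involving both $H$ and $H^*$ are negligible.

### Step 3: the samples of $v$ are nearly unimodular

We claim that
$$\sum_{k\in\mathbb Z}\big||v(k/N)|-\mathbf 1_{0\le k<n}\big|\lesssim N/L.\tag{20}$$

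On $[W,N-W]$, up to a negligible error,
$$v=\big(1+\mathbf H+\tfrac12\mathbf H^2-\tfrac18\mathbf H^4\big)(1+r-\bar r)+O(|\mathbf H|^2|r|).$$
Since $\mathbf H$ and $r-\bar r$ are purely imaginary, the two factors have moduli $1+O(|\mathbf H|^6)$ and $1+O(|r|^2)$. Thus $||v|-1|\lesssim L^{-3}+|r|/L$. We have $nL^{-3}=1$, and (19) gives $\sum_k|r(k/N)|\lesssim N$. So this range contributes $\tilde O(N/L)$.

Near the left end, $\mathbf H$ is negligible, and there are three ranges.

* On $[1/L,W]$ we have $|v|=1+\tilde O(1/L)$ by (7). There are $\tilde O(N)$ sample points.
* On $[0,1/L]$ we have $v=O(1)$. There are $O(N/L)$ sample points.
* On $[-W^4,0)$ we have $v=\tilde O(1/L)$. There are $\tilde O(N)$ sample points.

The right end is treated in the same way, and $v$ lives on $[-W^4,N+W^4]$. This proves (20).

### Step 4: the transform of $v$

We claim that, uniformly on $\mathbb R$,
$$Uv=F+\bar g+\tilde O(1/L),\qquad F=\bar Y+\bar Y^*-1+G+G^*.\tag{21}$$
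The main terms come from (4), from $Ur_0=\bar g$, and from (17) and
$$U(\tfrac12H^2+r_1)=\overline{\nu^\flat}+\tilde O(1/L),$$
together with their reflections. The last formula is Proposition 6(iii). The remaining terms, and their reflections, are bounded as follows.

* By Lemma 5(a), $\|U\nu^\flat\|_\infty\le\|\nu^\flat\|_1\lesssim1/L$.
* Up to a negligible function, $H^4$ is a chirp of rate $0$ and bandwidth $\tilde O(L)$. Lemma 4(b) gives $\|U(H^4)\|_\infty\lesssim L\cdot L^{-2}$.
* Each $\bar\rho$ has rate $1$, so Lemma 4(b) gives $\|U\bar\rho\|_\infty\lesssim1/L$.
* By (8), (19) and Proposition 6(i),
$$\|f_j\rho\|_\infty\lesssim\sup_{x\ge1}\frac{\sqrt x}{|j|L(L+x)}\le\frac1{|j|L^{3/2}}.$$
The chirps $f_j\rho$ and $f_j\bar\rho$ have $1+\alpha=1/j$ and $1+\alpha=2+1/j$ respectively. By Lemma 4(b), their transforms are $\tilde O(L^{-3/2})$. The same holds with $f_j^*$ in place of $f_j$. Summing over $j$ gives $\|U(\mathbf H(r-\bar r))\|_\infty\lesssim JL^{-3/2}\le1/L$.

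This proves (21).

### Step 5: conclusion

The function $v$ has spectrum in $[-2N,2N]$. By Lemma 4(a), $Uv$ lives on $[-4N,4N]$, so only $O(1)$ values of $l$ matter in (3). Also $F$ lives on $[0,N]$, and $F(\xi+N)=F(-\xi)$.

For $|\xi|\le N/2$, the sum over $l$ in (3) therefore equals
$$F(\xi)+e(-N\xi-n/2)F(-\xi)+\overline{g(\xi)}+\tilde O(1/L).$$
This has modulus $1+\tilde O(1/L)$ in each of the following ranges.

* For $|\xi|\le1/L$ it equals $\overline{Z(\xi)+g(\xi)}+\tilde O(1/L)$ by (7). Apply Lemma 7.
* For $1/L\le|\xi|\le W$ its modulus is $|Y(|\xi|)|+\tilde O(1/L)$. Apply (7).
* For $W\le|\xi|\le N/2$ its modulus is $|1+G(|\xi|)|+\tilde O(1/L)$. Apply (18).

For $0\le k<n$ set
$$a_k=e(k^2/2n)\,\frac{v(k/N)}{|v(k/N)|},$$
with $a_k=1$ if $v(k/N)=0$. By (20), $P(e(-\xi/N))$ differs from the sum on the left of (3) by $\tilde O(N/L)$. Hence $|P|=N+\tilde O(N/L)$ on the whole circle. Taking $\eta$ small in terms of $\varepsilon$ proves Theorem 1. ∎

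*Proof of Corollary 2.* Apply Theorem 1 with $\varepsilon/2$, and write $|P|^2=n(1+w)$. Then $w$ has mean zero and $\|w\|_\infty\ll n^{-1/3+\varepsilon/2}$. Thus
$$\|P\|_4^4-n^2=n^2\int w^2\ll n^{4/3+\varepsilon}.$$
For large $n$ we also have
$$\log\frac{\|P\|_0}{\sqrt n}=\frac12\int\log(1+w)\ge-\int w^2\ge-O(n^{-2/3+\varepsilon}).$$
Finally, $\|P\|_1\ge\|P\|_0$ by Jensen's inequality. ∎

## 7. Proof of Theorem 3

Here it suffices to cancel the boundary contribution in expectation. The target bound is $\tilde O(\sqrt N)$.

### The smoothed sequence

Let $b_k=e(k^2/2n)\chi_0(k/N)$. After negligible changes we may assume that $|b_k|\le1$, that $b_k=0$ outside $[0,n)$, and that $b_k=e(k^2/2n)$ for $WN\le k\le n-WN$. By (3) and (4),
$$\sum_{u\in\mathbb Z}C_u(b)e(u\theta)=\Big|\sum_kb_ke(k\theta)\Big|^2\le n+1 .$$

The function $A(x)=\chi_0(x+u/N)\overline{\chi_0(x)}$ has spectrum in $[-1,1]$. By Poisson summation, $|C_u(b)|=N|\sum_l\hat A(lN-u/N)|$ up to a negligible error. This is negligible for $N<u<n-N$. For $u\ge n-N$, the function $A$ itself is negligible.

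So the trigonometric polynomial on the left below is nonnegative, and the Fejér–Riesz theorem gives
$$n+2-\sum_{|u|\le N}C_u(b)e(u\theta)=n\Big|\sum_{0\le t\le N}q_te(t\theta)\Big|^2 .$$
Put $R_u=\sum_tq_{t+u}\overline{q_t}$. Then
$$|R_u|\le R_0\lesssim1/N,\qquad nR_u=-C_u(b)\ \ (1\le u\le N),\qquad R_u=0\ \ (u>N).\tag{22}$$
In particular $C_u(b)\lesssim N$ for all $u\ge1$.

### A random phase correction

Let $z_i$ be independent and uniform on the unit circle. Put
$$h_k=\sum_tq_tz_{k-t},\qquad \phi_k=2\operatorname{Im}(h_k\overline{b_k}),\qquad d_k=b_ke^{i\phi_k}.$$
Fix $1\le u<n$, and write $w_k=b_{k+u}\overline{b_k}$ and $\Delta_k=\phi_{k+u}-\phi_k$. Then $C_u(d)=\sum_kw_ke^{i\Delta_k}$. Khintchine's inequality gives $\|\Delta_k\|_{L^p(\mathbb P)}\lesssim N^{-1/2}$.

*The mean.* We have $\mathbb Eh_{k+u}\overline{h_k}=R_u$ and $\mathbb Eh_kh_{k'}=0$. Taylor's formula gives
$$\mathbb Ee^{i\Delta_k}=1-R_0(|b_k|^2+|b_{k+u}|^2)+R_u\overline{w_k}+\overline{R_u}w_k+\tilde O(N^{-3/2}).$$
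Next,
$$\sum_kw_k(|b_k|^2+|b_{k+u}|^2)=2C_u(b)+O(WN)\lesssim N .$$
For $u\le N$ we have $\sum_k|w_k|^2=n+O(WN)$. We also have $\sum_kw_k^2=O(WN)$, because $\sum_{k=0}^{n-1}e(2uk/n)=0$. By (22), for every $u\ge1$,
$$\mathbb EC_u(d)=C_u(b)+nR_u+\tilde O(\sqrt N)=\tilde O(\sqrt N).$$

*The linear fluctuation.* The sum $\sum_kw_k\Delta_k$ consists of four sums of the form $\sum_k\alpha_kh_k$ or their conjugates. In each, $\alpha_k$ is bounded and supported on an interval of length at most $n$. Apart from $O(WN)$ indices, it equals $e(\pm k^2/2n+\beta k+\beta')$ there, for some real $\beta,\beta'$.

Van der Corput's second derivative test gives $\sup_\theta|\sum_k\alpha_ke(k\theta)|\lesssim N$. By Khintchine's inequality and Parseval's identity, each of the four sums has $L^p(\mathbb P)$ norm $\lesssim NR_0^{1/2}\lesssim\sqrt N$.

*The remaining fluctuation.* The variables $X_k=w_k(e^{i\Delta_k}-1-i\Delta_k)$ have $L^p(\mathbb P)$ norm $\lesssim1/N$. Each depends only on the $z_i$ with
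$$i\in[k-N,k]\cup[k+u-N,k+u].$$
Each of these index sets meets $O(N)$ others. Greedy colouring therefore splits the $X_k$ into $O(N)$ families of independent variables, of sizes $n_1,n_2,\dots$ with $\sum n_i\le n$. By Burkholder's inequality and Cauchy–Schwarz,
$$\Big\|\sum_k(X_k-\mathbb EX_k)\Big\|_{L^p(\mathbb P)}\lesssim\frac1N\sum_i\sqrt{n_i}\ll\frac{\sqrt{Nn}}N=\sqrt N .$$

Markov's inequality with large $p$, and a union bound over $u$, give an outcome with $C_u(d)\lesssim\sqrt N$ for all $u\ge1$.

### Rounding

Fix this outcome. For $0\le k<n$ take independent random signs and put
$$a_k=d_k\pm i\sqrt{1-|d_k|^2}\;\frac{d_k}{|d_k|},$$
reading $d_k/|d_k|$ as $1$ if $d_k=0$. Then $|a_k|=1$, and $\mathbb EC_u(a)=C_u(d)$ for $u\ge1$.

Only $O(WN)$ signs matter, and each changes $C_u(a)$ by at most $4$. Azuma's inequality and a union bound give a choice of signs with $C_u(a)-C_u(d)\ll\sqrt{WN\log n}$ for all $u\ge1$. Hence $C_u(a)\lesssim\sqrt N=n^{1/4}$. Taking $\eta$ small proves Theorem 3. ∎
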